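\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{latexsym}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{The growth of orders and of subgroups of semisimple $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the number of orders of bounded index in a number field of degree $n$, or in $\Z^{n}$, grows with exponent $(3-2\sqrt{2})n+O(\sqrt{n\log n})$. The same formula holds for the degree of subgroup growth of every compact $p$-adic analytic group whose Lie algebra is semisimple of dimension $n$. Both results come from one estimate for the number of subalgebras of a $\Z_{p}$-algebra that need not satisfy any identity.
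\end{abstract}

\section{Introduction}
Throughout, $p$ is an arbitrary prime and $\rho=3-2\sqrt{2}=0.1715\ldots$ \\ \\
Recall that an {\it order} of a number field $K$ is a unital subring of finite index in the ring of integers $\OO_{K}$. We allow $K$ to be a product of number fields, so that the case $\OO_{K}=\Z^{n}$ is included. Recall also \cite{DDMS} that a profinite group is {\it $p$-adic analytic} if it has an open subgroup that is a finitely generated powerful pro-$p$ group. \\ \\
{\bf Definition}. Let $\sigma_{K}(T)$ be the number of orders of index at most $T$ in $\OO_{K}$. For a compact $p$-adic analytic group $G$, let $\sigma_{G}(T)$ be the number of open subgroups of index at most $T$. The corresponding {\it growth exponents} are
$$\alpha(K)=\limsup_{T\to\infty}\frac{\log\sigma_{K}(T)}{\log T},\qquad \alpha(G)=\limsup_{T\to\infty}\frac{\log\sigma_{G}(T)}{\log T}.$$
\mbox{}\\
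The problem of finding the rate of growth of the subrings of $\Z^{n}$ goes back to Bhargava (see \cite{Liu,Ish}). Let $K$ have degree $n$. The exponent $\alpha(K)$ is known for $n\leq 5$ (see \cite{KMT}). In general a construction of Brakenhoff \cite{Bra}, taken further by Isham \cite{Ish}, gives $\alpha(K)\geq\rho n-O(1)$. The best upper bound known to us is that of Kaplan, Marcinek and Takloo-Bighash \cite{KMT}, namely $\alpha(K)\leq n/2-7/6$ for $n\geq 6$. This leaves the leading term undetermined. \\ \\
The position for groups is similar. The degree of subgroup growth lies between two different linear functions of the dimension (see \cite{LS}, and \cite{Sha,Klo} for discrete groups). There are exact calculations in small dimension, such as those of Ilani \cite{Ila} for congruence subgroups of $\mathrm{SL}_{2}(\Z_{p})$. As far as we know, the leading term of $\alpha(\mathrm{SL}_{d}(\Z_{p}))$ for large $d$ has not been found. \\ \\
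In this paper we determine the leading term in both problems. If $K$ has degree $n\geq 2$, and if the Lie algebra of $G$ is semisimple of dimension $n$, then
$$\rho n-1\ \leq\ \alpha(K),\ \alpha(G)\ \leq\ \rho n+O(\sqrt{n\log n}),$$
where the implied constant is absolute. The new part is the upper bound. We do not find the exact exponent for a fixed $n$. Our constants are not optimised, and we improve on \cite{KMT} only when $n$ is large. \\ \\
Our method has a parallel in the work of de las Heras and Traustason \cite{HT} on powerful groups of type $(2,\ldots,2)$. They replace such a group $H$ by the commutator map $H/H^{p}\times H/H^{p}\rightarrow H^{p}$, which is an alternating product over $\F_{p}$ subject to no further identity. Powerfully abelian chains, whose steps satisfy $[H_{i},H_{i}]\leq H_{i+1}^{p}$, then become linear algebra, and in rank $3$ powerful simplicity becomes the condition $V\cdot V=V$. We work with triples of lattices with $PQ\subseteq M$, which resemble the steps of such a chain. From a triple we keep only the bilinear map
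$$P/pP\times Q/pQ\rightarrow M/pM.$$
If $p$ is odd, $P=Q$ is the Lie lattice of a uniform group $U$ and $M=pP$, this is the algebra that \cite{HT} attaches to $U/U^{p^{2}}$. We show that every subalgebra lies, up to a small error, inside a triple whose bilinear map satisfies a robust form of $V\cdot V=V$, and that there are few such triples. As no identity is used, rings and Lie rings are treated together. \\ \\
Two ideas are borrowed. The use of a few elements whose products span all products comes from Sims \cite{Sim}. Covering a large family by a small number of sets, each determined by a short certificate, is the container method \cite{KW,BMS,ST}. \\ \\
Section 2 contains the linear algebra over $\F_{p}$. In Section 3 we attach a triple, called an envelope, to each subalgebra and we count the envelopes. In Section 4 we deduce the main estimate. We apply it to orders in Section 5, where we also count all orders of degree $n$ by discriminant, and to groups in Section 6.

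\section{Bilinear maps}
In this section $X$, $Y$ and $W$ are finite dimensional vector spaces over $\F_{p}$. For large fields a sharper form of our first lemma is due to Flanders \cite{Fla}. The halving argument, which works over every field, follows Haramaty and Shpilka \cite{HS}.

\begin{lemm}\label{flanders}
Suppose that every member of a linear space of bilinear forms on $X\times Y$ has rank at most $r$. Then there are subspaces $X'\leq X$ and $Y'\leq Y$, each of codimension at most $2r$, such that all these forms vanish on $X'\times Y'$.
\end{lemm}
\noindent{\bf Proof}\ \ We use induction on $r$, and may assume that some form $B$ in the space has rank $r\geq 1$. Its left and right radicals $X_{0}$ and $Y_{0}$ have codimension $r$. Let $B'$ be any form in the space, and let $m$ be its rank on $X_{0}\times Y_{0}$. Choose bases whose first $m$ vectors lie in $X_{0}$ and $Y_{0}$ respectively, in such a way that
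$$B=\left[\begin{array}{cc}0&0\\0&B_{22}\end{array}\right],\qquad B'=\left[\begin{array}{cc}B'_{11}&B'_{12}\\B'_{21}&B'_{22}\end{array}\right]$$
with $B'_{11}$ invertible of size $m$. Put $S=B'_{22}-B'_{21}(B'_{11})^{-1}B'_{12}$. The forms $B'$ and $B'+B$ have ranks $m+\rk S$ and $m+\rk(S+B_{22})$, and both are at most $r$. Hence $r=\rk B_{22}\leq 2(r-m)$, that is $m\leq r/2$. The induction hypothesis, applied on $X_{0}\times Y_{0}$, gives subspaces of codimension at most $r+2\lfloor r/2\rfloor\leq 2r$. $\Box$

\begin{lemm}\label{grid}
Let $8\leq r\leq t$ and let $B$ be a bilinear form on $X\times Y$ of rank at least $r$. Choose $x_{1},\ldots,x_{t}\in X$ and $y_{1},\ldots,y_{t}\in Y$ uniformly and independently. The probability that $B(x_{i},y_{j})=0$ for all $i,j$ is at most $p^{1-tr/8}$.
\end{lemm}
\noindent{\bf Proof}\ \ The functionals $B(x_{i},\cdot)$ are independent and uniform in a space of dimension at least $r$. Let $u=\lfloor r/2\rfloor$. If their span has dimension at most $u$, then it is spanned by some $u$ of them. This has probability at most
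$$\binom{t}{u}p^{-(r-u)(t-u)}\leq 2^{t}p^{-tr/4}\leq p^{-tr/8}.$$
If the span has larger dimension, then it annihilates all the $y_{j}$ with probability at most $p^{-tr/2}$. The sum of the two bounds is at most $p^{1-tr/8}$. $\Box$ \\ \\
{\bf Definition}. Let $C$ be a positive integer. A trilinear form $\tau:X\times Y\times W\rightarrow\F_{p}$ is {\it $C$-robust} if
$$\dim W'\leq C(\codim X'+\codim Y')$$
whenever $\tau$ vanishes on a product of subspaces $X'\times Y'\times W'$. \\ \\
For an algebra $V$ and the form $\tau(x,y,w)=w(xy)$ on $V\times V\times V^{*}$, the case $X'=Y'=V$ of this condition says that $V\cdot V=V$.

\begin{prop}\label{generate}
Let $\tau$ be $C$-robust with $\dim W\leq n$, where $n\geq 2$. Let $s$ be an integer with $s\geq n/C+320C\log_{2}n$. Then there are $x_{1},\ldots,x_{s}\in X$ and $y_{1},\ldots,y_{s}\in Y$ such that no non-zero $w\in W$ satisfies $\tau(x_{i},y_{j},w)=0$ for all $i,j$.
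\end{prop}
\noindent{\bf Proof}\ \ We choose the vectors in rounds. Let $W_{0}$ be the subspace of those $w$ that vanish on all pairs of vectors chosen so far, and put $e=\dim W_{0}$. Suppose first that $e\geq 64C$. Let
$$r=\lfloor e/(8C)\rfloor\geq 8,\qquad t=r+256C.$$
As $r\geq e/(16C)$, we have $tr/8\geq 2e$. Choose $t$ new vectors at random in each of $X$ and $Y$. By Lemma \ref{grid}, the expected number of $w\in W_{0}$ for which $\tau(\cdot,\cdot,w)$ has rank at least $r$ and vanishes on all the new pairs is at most $p^{e}p^{1-2e}<1$. Fix a choice for which there is no such $w$. Every form in the new space $W_{0}$ then has rank less than $r$. By Lemma \ref{flanders} and robustness, this space has dimension at most $4Cr\leq e/2$.

After at most $\log_{2}n$ rounds we reach $e<64C$, having used at most $n/(4C)+256C\log_{2}n$ vectors on each side. By robustness $\tau(\cdot,\cdot,w)\neq 0$ for every $w\neq 0$, so we can always lower $e>0$ by adding one more pair. Fewer than $64C$ further pairs therefore finish the construction. $\Box$ \\ \\
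We also need the following standard fact.

\begin{lemm}\label{poly}
A polynomial of degree at most $e$ over $\F_{p}$ that is non-zero at some point of $\F_{p}^{N}$ is non-zero at a proportion at least $2^{-e}$ of the points.
\end{lemm}
\noindent{\bf Proof}\ \ Reduce all exponents below $p$ and use induction on $N$. If the degree in the last variable is $i$, the leading coefficient is non-zero at a proportion at least $2^{i-e}$ of the points of $\F_{p}^{N-1}$. Above each of these points the proportion of non-zeros is at least $1-i/p\geq 1/(i+1)\geq 2^{-i}$. $\Box$

\section{Envelopes}
Let $V$ be a vector space of dimension $n\geq 2$ over $\Q_{p}$ with an arbitrary bilinear product. A {\it lattice} is the $\Z_{p}$-span of a basis of $V$, and a {\it subalgebra} will mean a lattice that is closed under the product. Fix a subalgebra $A$. For a lattice $P=gA$, where $g\in\mathrm{GL}(V)$, let $\nu(P)$ be the $p$-adic valuation of $\det g$. Thus $|A:P|=p^{\nu(P)}$ when $P\subseteq A$. We write $\ell$ for the length of a finite $\Z_{p}$-module and put
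$$\delta(P,Q)=\ell(P/(P\cap Q)).$$
As $(P\cap Q)/(P\cap Q\cap R)$ embeds in $Q/(Q\cap R)$, we have
\begin{equation}\label{delta}
\delta(P,R)\leq\delta(P,Q)+\delta(Q,R),\qquad \nu(Q)-\nu(P)=\delta(P,Q)-\delta(Q,P).
\end{equation}
\mbox{}\\
{\bf Definition}. Let $c\geq 0$ be an integer. We say that $A$ has {\it defect at most $c$} if
$$\nu(M)\leq\nu(P)+\nu(Q)+c$$
for all lattices $P,Q,M$ with $PQ\subseteq M$. \\ \\
In this section and the next we assume that $A$ has defect at most $c$. We fix the integers
$$C=\left\lceil\sqrt{n/\log_{2}n}\,\right\rceil,\qquad s=\lceil n/C+640C\log_{2}n\rceil.$$
Both $n/C$ and $s$ are $O(\sqrt{n\log n})$, and Proposition \ref{generate} applies with this $s$ to $(C+1)$-robust forms. \\ \\
{\bf Definition}. A {\it triple} consists of lattices $(P,Q,M)$ with $P,Q\subseteq A$ and $PQ\subseteq M$. Given a triple and a subalgebra $\Lambda\subseteq A$, put
$$D=\nu(P)+\nu(Q)-\nu(M)+c,\qquad J=\delta(\Lambda,P)+\delta(\Lambda,Q)+\delta(M,\Lambda).$$
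An {\it envelope} of $\Lambda$ is a triple for which $D+CJ$ is as small as possible. \\ \\
Envelopes exist because $D$ and $J$ are non-negative integers. The number $J$ measures the failure of the inclusions $M\subseteq\Lambda\subseteq P\cap Q$.

\begin{lemm}\label{small}
Let $(P,Q,M)$ be an envelope of a subalgebra $\Lambda$ of index $p^{k}$ in $A$, and put $\kappa=k+c$. Then $J\leq\kappa/C$ and $\nu(P)+\nu(Q)\leq 3\kappa$.
\end{lemm}
\noindent{\bf Proof}\ \ For the triple $(\Lambda,\Lambda,\Lambda)$ we have $D+CJ=\kappa$. As $D\geq 0$ for every triple, the first claim follows. By (\ref{delta}) we have $\nu(P)+\nu(Q)\leq 2k+J$, which gives the second. $\Box$

\begin{lemm}\label{robust}
Let $(P,Q,M)$ be an envelope and let $(P',Q',M')$ be any triple. Put
$$e=\delta(P',P)+\delta(Q',Q)+\delta(M,M'),\qquad r=\delta(P,P')+\delta(Q,Q')+\delta(M',M).$$
Then $e\leq(C+1)r$.
\end{lemm}
\noindent{\bf Proof}\ \ By (\ref{delta}), the values of $D$ and $J$ for the second triple satisfy $D'=D+r-e$ and $J'\leq J+r$. Now use $D+CJ\leq D'+CJ'$. $\Box$

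\begin{prop}\label{count}
Let $\kappa=k+c$. At most $2^{4n}p^{6s\kappa}$ triples occur as envelopes of subalgebras of index $p^{k}$ in $A$.
\end{prop}
\noindent{\bf Proof}\ \ Let $(P,Q,M)$ be such an envelope, and consider the $\F_{p}$-spaces
$$W_{P}=(A\cap p^{-1}P)/P,\qquad W_{Q}=(A\cap p^{-1}Q)/Q,\qquad \overline{M}=p^{-1}M/M.$$
Call a point $(x_{1},\ldots,x_{2s},y_{1},\ldots,y_{2s})$ of $P^{2s}\times Q^{2s}$ a {\it certificate} for the triple if
\begin{itemize}
\item[(a)] the products $x_{i}y_{j}$ span $M/pM$;
\item[(b)] the map $W_{Q}\rightarrow\overline{M}^{\,2s}$, $w\mapsto(x_{i}w)_{i}$, is injective;
\item[(c)] the map $W_{P}\rightarrow\overline{M}^{\,2s}$, $w\mapsto(wy_{j})_{j}$, is injective.
\end{itemize}
The maps in (b) and (c) are well defined because $PQ\subseteq M$. \\ \\
{\it Step 1}. (Certificates exist). Consider the form $\tau(x,y,w)=w(xy)$ on
$$P/pP\times Q/pQ\times(M/pM)^{*},$$
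and suppose that it vanishes on $X'\times Y'\times W'$. Let $P'\subseteq P$ and $Q'\subseteq Q$ be the preimages of $X'$ and $Y'$, and let $M'\subseteq M$ be the preimage of the annihilator of $W'$. Then $(P',Q',M')$ is a triple, and in Lemma \ref{robust} we have $e=\dim W'$ and $r=\codim X'+\codim Y'$. Thus $\tau$ is $(C+1)$-robust. By Proposition \ref{generate}, there are $s$ elements of $P$ and $s$ elements of $Q$ whose products span $M/pM$.

Next consider the form $\tau(x,f,w)=f(xw)$ on $P/pP\times\overline{M}^{\,*}\times W_{Q}$, and suppose that it vanishes on $X'\times Y'\times W'$. Let $P'\subseteq P$ be the preimage of $X'$, let $Q'\supseteq Q$ be the preimage of $W'$, and let $M'\supseteq M$ be the preimage of the annihilator of $Y'$. Then $Q'\subseteq A$ and $P'Q'\subseteq M'$, so we again have a triple with $e=\dim W'$ and $r=\codim X'+\codim Y'$. This form is therefore also $(C+1)$-robust, and Proposition \ref{generate} gives $s$ elements of $P$ that ensure (b). In the same way $s$ elements of $Q$ ensure (c). Together these elements form a certificate. \\ \\
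{\it Step 2}. (There are many certificates). Each of (a), (b), (c) says that a certain matrix over $\F_{p}$ has full rank. The entries depend only on the $x_{i}$ modulo $pP$ and the $y_{j}$ modulo $pQ$. They are bilinear in (a) and linear in (b) and (c). In each matrix choose a maximal minor that is non-zero at the certificate of Step 1. These minors have size at most $n$, so their product has degree at most $4n$. Give $A^{4s}$ its Haar probability measure. By Lemmas \ref{poly} and \ref{small}, the certificates form a subset of measure at least
$$2^{-4n}p^{-2s(\nu(P)+\nu(Q))}\geq 2^{-4n}p^{-6s\kappa}.$$
\mbox{}\\
{\it Step 3}. (A certificate determines its triple). By (a) and Nakayama's Lemma, $M$ is the $\Z_{p}$-span of the $x_{i}y_{j}$. The lattice $\{z\in A:\,x_{i}z\in M\mbox{ for all }i\}$ contains $Q$. If it were larger, it would contain an element of order $p$ modulo $Q$, contrary to (b). So it equals $Q$. Likewise $P=\{z\in A:\,zy_{j}\in M\mbox{ for all }j\}$. \\ \\
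Different envelopes thus have disjoint sets of certificates in $A^{4s}$, and the result follows from Step 2. $\Box$

\section{Growth}
The constant $\rho$ enters through the identity
\begin{equation}\label{square}
e(b-e)=\rho\, b(b+e)-\left(e-(\sqrt{2}-1)b\right)^{2}.
\end{equation}

\begin{lemm}\label{abelian}
An abelian group $B$ of order $p^{m}$ with $n$ generators has at most $(2m+2)^{n}p^{\rho n(m+i)}$ subgroups of index $p^{i}$.
\end{lemm}
\noindent{\bf Proof}\ \ By duality we may count subgroups of order $p^{i}$. They fall into at most $(m+1)^{n}$ isomorphism classes. Let $E$ be one of them, and put $b_{t}=\dim p^{t-1}B/p^{t}B$ and $e_{t}=\dim p^{t-1}E/p^{t}E$ for $t\geq 1$. These numbers are at most $n$, and their sums are $m$ and $i$. By \cite[Chapter II]{Mac},
$$|\mathrm{Hom}(E,B)|=p^{\sum e_{t}b_{t}},\qquad |\mathrm{Aut}(E)|=p^{\sum e_{t}^{2}}\prod_{t}\prod_{j=1}^{e_{t}-e_{t+1}}(1-p^{-j})\geq 2^{-n}p^{\sum e_{t}^{2}}.$$
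So at most $2^{n}p^{\sum e_{t}(b_{t}-e_{t})}$ subgroups of $B$ are isomorphic to $E$. By (\ref{square}) we have $e_{t}(b_{t}-e_{t})\leq\rho n(b_{t}+e_{t})$, and summing over $t$ gives the result. $\Box$ \\ \\
We now put
$$\beta_{n}=\rho n+\frac{2n}{C}+6s=\rho n+O(\sqrt{n\log n}).$$
This number depends only on $n$.

\begin{theo}\label{main}
Suppose that $A$ has rank $n\geq 2$ and defect at most $c$. Then the number of subalgebras of index $p^{k}$ in $A$ is at most
$$(k+c+1)^{7n+9}\,p^{\beta_{n}(k+c)}.$$
\end{theo}
\noindent{\bf Proof}\ \ Let $\kappa=k+c$. The case $\kappa=0$ is trivial, so assume that $\kappa\geq 1$. Fix a triple $(P,Q,M)$. We count the subalgebras $\Lambda$ of index $p^{k}$ that have it as an envelope. Let $R$ be whichever of $P$ and $Q$ has the larger value of $\nu$, taking $P$ if the values are equal. Then $\nu(M)\leq 2\nu(R)+c$. Put
$$M_{0}=M\cap R,\qquad \Lambda_{1}=\Lambda\cap R,\qquad \Lambda_{2}=\Lambda_{1}+M_{0},$$
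so that $M_{0}\subseteq\Lambda_{2}\subseteq R$. Let
$$j_{1}=\ell(\Lambda/\Lambda_{1}),\quad j_{2}=\ell(\Lambda_{2}/\Lambda_{1}),\quad m=\ell(R/M_{0}),\quad i=\ell(R/\Lambda_{2}).$$
We have $j_{1}=\delta(\Lambda,R)$ and $j_{2}=\delta(M_{0},\Lambda)\leq\delta(M,\Lambda)$, and so $j_{1}+j_{2}\leq J$. By (\ref{delta}) we also have $\delta(M,R)\leq J$. Therefore
\begin{eqnarray*}
m & = & \nu(M)+\delta(M,R)-\nu(R)\ \leq\ \nu(R)+c+J,\\
i & \leq & \nu(\Lambda_{1})-\nu(R)\ \leq\ k+J-\nu(R).
\end{eqnarray*}
Adding these and using Lemma \ref{small}, we get
$$m+i\leq\kappa+2\kappa/C\leq 3\kappa,\qquad j_{1}+j_{2}\leq\kappa/C.$$
There are at most $(3\kappa+1)^{3}$ possibilities for $(i,j_{1},j_{2})$. Fix one of them. By Lemma \ref{abelian}, applied to $R/M_{0}$, there are at most $(6\kappa+2)^{n}p^{\rho n(\kappa+2\kappa/C)}$ choices for $\Lambda_{2}$. A lattice has fewer than $p^{n}$ sublattices of index $p$, and it has index $p$ in fewer than $p^{n}$ lattices. So there are then at most $p^{nj_{2}}$ choices for $\Lambda_{1}$ and at most $p^{nj_{1}}$ for $\Lambda$.

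Since $2\rho+1<2$, a given triple is an envelope of at most
$$(6\kappa+2)^{n+3}p^{(\rho n+2n/C)\kappa}$$
subalgebras of index $p^{k}$. We multiply this by the bound of Proposition \ref{count}. As $2\leq\kappa+1$ and $6\kappa+2\leq(\kappa+1)^{3}$, the theorem follows. $\Box$ \\ \\
The lower bounds in the next two sections come from the following well-known count (compare \cite{Bra,LS}).

\begin{lemm}\label{lower}
Let $N\geq 1$ and let $d$ be the integer nearest to $(\sqrt{2}-1)N$. For every $a\geq 1$, the group $(\Z/p^{a}\Z)^{N}$ has at least $p^{ad(N-d)}$ subgroups of index $p^{ad}$. Furthermore
$$\frac{d(N-d)}{N+d}\geq\rho N-\frac{1}{4}.$$
\end{lemm}
\noindent{\bf Proof}\ \ Take the graphs of the homomorphisms $(\Z/p^{a}\Z)^{N-d}\rightarrow(\Z/p^{a}\Z)^{d}$. The inequality follows from (\ref{square}) with $b=N$ and $e=d$. $\Box$

\section{Orders in number fields}
\begin{lemm}\label{etale}
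Let $V$ be a product of finite extensions of $\Q_{p}$ and let $A$ be its maximal order. Then $A$ has defect at most $0$.
\end{lemm}
\noindent{\bf Proof}\ \ Let $PQ\subseteq M$. As $A$ is a product of discrete valuation rings, the $A$-module generated by $P$ is $zA$ for some invertible $z\in V$. Multiplying $P$ and $M$ by $z^{-1}$ changes $\nu(P)$ and $\nu(M)$ by the same amount, so we may assume that $P$ generates $A$ as an $A$-module. Then $\nu(P)\geq 0$, and it is enough to show that $\nu(M)\leq\nu(Q)$.

Let $S$ be the ring of integers of a finite unramified extension of $\Q_{p}$ whose residue field has more than $n$ elements. We use a subscript $S$ for extension of scalars. The ring $A_{S}$ has at most $n$ maximal ideals. Each of them contains $pP_{S}$ but not $P_{S}$, and so defines a proper subspace of $P_{S}/pP_{S}$. These subspaces cannot cover $P_{S}/pP_{S}$. Hence $P_{S}$ contains a unit $u$ of $A_{S}$. Multiplication by $u$ has determinant in $S^{\times}$ and maps $Q_{S}$ into $M_{S}$. Comparing valuations of determinants gives $\nu(M)\leq\nu(Q)$. $\Box$

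\begin{theo}\label{orders}
Let $K$ be a product of number fields of total degree $n\geq 2$. The number of orders of index $m$ in $\OO_{K}$ is at most $d(m)^{7n+9}m^{\beta_{n}}$, where $d(m)$ is the number of divisors of $m$. Moreover
$$\rho n-1\leq\alpha(K)\leq\beta_{n}+1.$$
In particular $\alpha(K)=(3-2\sqrt{2})n+O(\sqrt{n\log n})$, uniformly in $K$.
\end{theo}
\noindent{\bf Proof}\ \ An order is determined by its completions. If its index is $m=\prod p^{k_{p}}$, its completion at $p$ is a subalgebra of index $p^{k_{p}}$ in the maximal order $\OO_{K}\otimes\Z_{p}$. The first claim thus follows from Lemma \ref{etale} and Theorem \ref{main}. Since $d(m)=m^{o(1)}$, summing over $m\leq T$ gives the upper bound for $\alpha(K)$.

For the lower bound we follow \cite{Bra}. Every additive subgroup between $\Z+p^{2a}\OO_{K}$ and $\Z+p^{a}\OO_{K}$ is an order. The quotient of these two groups is $(\Z/p^{a}\Z)^{N}$ with $N=n-1$, and the larger one has index $p^{aN}$ in $\OO_{K}$. By Lemma \ref{lower} there are at least $p^{ad(N-d)}$ orders of index $p^{a(N+d)}$. Letting $a$ grow, we get $\alpha(K)\geq\rho(n-1)-1/4\geq\rho n-1$. $\Box$ \\ \\
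Because the bound is uniform in $K$, we can also let the field vary. Lemke Oliver and Thorne \cite{LT} proved that there is an absolute constant $\gamma$ such that, for $n\geq 6$, the number of fields of degree $n$ with absolute discriminant at most $T$ is $O_{n}(T^{\gamma(\log n)^{2}})$.

\begin{coro}
Let $n\geq 6$. For $T$ large in terms of $n$, the number of isomorphism classes of orders in number fields of degree $n$ with absolute discriminant at most $T$ is
$$T^{\frac{3-2\sqrt{2}}{2}n+O(\sqrt{n\log n})}.$$
\end{coro}
\noindent{\bf Proof}\ \ An order of index $m$ in $\OO_{K}$ has discriminant $m^{2}\,\mathrm{disc}(K)$. For the upper bound, multiply the number of fields by the bound for $\sigma_{K}(T^{1/2})$ given by Theorem \ref{orders}. For the lower bound, fix $K$ and $p$ and use the orders constructed in that proof, with $a$ as large as the discriminant allows. At most $n$ of them lie in any one isomorphism class. $\Box$

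\section{Groups with semisimple Lie algebra}
We use the following theorem of Kempf and Ness \cite{KN}. Let a connected complex reductive group act linearly on a space with a Hermitian norm that is invariant under a maximal compact subgroup. If the function $g\mapsto\|gv\|^{2}$ has a critical point at the identity, then the orbit of $v$ is closed.

\begin{lemm}\label{semisimple}
Let $V$ be a non-zero semisimple Lie algebra over $\Q_{p}$ and let $A$ be a lattice in $V$ that is closed under the bracket. Then $A$ has defect at most $c$ for some $c$.
\end{lemm}
\noindent{\bf Proof}\ \ Embed $\Q_{p}$ in $\mathbb{C}$. Take a compact real form of $V\otimes\mathbb{C}$, and a basis of it that is orthonormal for the negative of the Killing form. The structure constants $\theta_{ijk}$ in this basis are real and alternating in all three indices. By the definition of the Killing form, the matrix $(\sum_{j,k}\theta_{ijk}\theta_{i'jk})_{i,i'}$ is the identity. The same holds with either of the other two indices in place of $i$.

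Let $\mathrm{SL}_{n}(\mathbb{C})^{3}$ act on $(\mathbb{C}^{n})^{\otimes 3}$. The derivative of $\|g\theta\|^{2}$ at the identity, in a direction $\xi$ belonging to one of the three factors, is then $2\,\mathrm{Re}\,\mathrm{tr}\,\xi=0$. So the orbit of $\theta$ is closed, and it does not contain $0$. Hence some homogeneous invariant polynomial $F$ of positive degree is non-zero at $\theta$. The invariants are spanned by those defined over $\Q$, so we may assume that $F$ has integer coefficients. Its degree is of the form $nh$, and an element $(g_{1},g_{2},g_{3})$ of $\mathrm{GL}_{n}^{3}$ multiplies $F$ by $(\det g_{1}\det g_{2}\det g_{3})^{h}$. In particular $F(\theta_{A})\neq 0$, where $\theta_{A}$ is the array of structure constants in a basis of $A$.

Now let $P=g_{1}A$, $Q=g_{2}A$ and $M=g_{3}A$ satisfy $[P,Q]\subseteq M$. With respect to the corresponding bases of $P$, $Q$ and $M$, the structure constants $\theta'$ lie in $\Z_{p}$. Thus
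$$F(\theta')=\left(\frac{\det g_{1}\det g_{2}}{\det g_{3}}\right)^{h}F(\theta_{A})\in\Z_{p}.$$
It follows that $\nu(M)\leq\nu(P)+\nu(Q)+c$, where $c$ is the valuation of $F(\theta_{A})$. $\Box$ \\ \\
Let $G$ be a compact $p$-adic analytic group of dimension $n$. We need the following facts from \cite[Chapters 3, 4, 8 and 9]{DDMS}.
\begin{itemize}
\item[(U1)] $G$ has an open normal uniform subgroup $U$. It is torsion-free, and all its closed subgroups are generated by $n$ elements.
\item[(U2)] The set $U$ carries the structure of a Lie algebra $L$ over $\Z_{p}$, free of rank $n$, in which $px=x^{p}$. The Lie algebra of $G$ is $L\otimes\Q_{p}$. Every open uniform subgroup of $U$ is a subalgebra of $L$.
\item[(U3)] The subgroup $U_{a}=U^{p^{a}}$ equals $p^{a}L$, and its multiplicative and additive cosets coincide. In particular $U$ and $L$ have the same Haar measure. Also $U_{a}/U_{2a}\cong(\Z/p^{a}\Z)^{n}$.
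\item[(U4)] There is an integer $b$, depending only on $n$, such that every open subgroup of $U$ has a normal open uniform subgroup of index at most $p^{b}$.
\end{itemize}
Let $\alpha(L)$ be the growth exponent of the number of subalgebras of $L$ of index at most $T$. The second step of the next proof is a profinite version of an inequality of Shalev \cite{Sha}.

\begin{lemm}\label{transfer}
We have $\alpha(G)\leq\alpha(L)+1$.
\end{lemm}
\noindent{\bf Proof}\ \ We first show that $\alpha(U)\leq\alpha(L)$. Let $H$ be open of index at most $T$ in $U$, and let $H_{0}\trianglelefteq H$ be given by (U4). By (U2) and (U3), $H_{0}$ is a subalgebra of index at most $p^{b}T$ in $L$. The group $H$ is a union of cosets of $H_{0}$, and it lies in the set $\{x\in L:\,p^{b}x\in H_{0}\}$. The measure of this set is at most $p^{bn}$ times that of $H_{0}$, so it contains at most $p^{bn}$ cosets of $H_{0}$. Each $H_{0}$ therefore arises from at most $2^{p^{bn}}$ subgroups $H$.

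Now let $H$ be open of index at most $T$ in $G$, where $T\geq 2$. Then $H_{1}=H\cap U$ has index at most $T$ in $U$, and there are finitely many possibilities for $E=HU$. Fix $E$ and $H_{1}$, and put $\Gamma=E/U$ and $N=N_{U}(H_{1})/H_{1}$. Then $H/H_{1}$ is a complement to $N$ in $N_{E}(H_{1})/H_{1}$. The $p$-group $N$ has order at most $T$, and so has derived length at most $1+\log_{2}\log_{2}T$.

Let $B=N^{(i)}/N^{(i+1)}$ be a factor of the derived series. A complement modulo $N^{(i)}$ has at most $|Z^{1}(\Gamma,B)|\leq|B|\cdot|H^{1}(\Gamma,B)|$ lifts modulo $N^{(i+1)}$. By (U1) the group $H^{1}(\Gamma,B)$ is generated by $n|\Gamma|$ elements, and it is annihilated by $|\Gamma|$. Its order is thus at most $|\Gamma|^{n|\Gamma|}$. Multiplying over the derived series, we find at most
$$T\cdot|\Gamma|^{n|\Gamma|(1+\log_{2}\log_{2}T)}=T^{1+o(1)}$$
choices for $H$. Hence $\alpha(G)\leq\alpha(U)+1$. $\Box$

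\begin{theo}\label{groups}
Let $G$ be a compact $p$-adic analytic group whose Lie algebra is semisimple of dimension $n>0$. Then
$$\rho n-1\leq\alpha(G)\leq\beta_{n}+1.$$
In particular $\alpha(G)=(3-2\sqrt{2})n+O(\sqrt{n\log n})$, uniformly in $G$ and $p$.
\end{theo}
\noindent{\bf Proof}\ \ By Lemma \ref{semisimple} and Theorem \ref{main} we have $\alpha(L)\leq\beta_{n}$, and Lemma \ref{transfer} gives the upper bound. For the lower bound, apply Lemma \ref{lower} to $U_{a}/U_{2a}$. It gives at least $p^{ad(n-d)}$ subgroups of index $|G:U|\,p^{a(n+d)}$ in $G$, for every $a\geq 1$. $\Box$

\begin{coro}
For every prime $p$ and every $d\geq 2$,
$$\alpha(\mathrm{SL}_{d}(\Z_{p}))=(3-2\sqrt{2})d^{2}+O(d\sqrt{\log d}).$$
\end{coro}
\noindent{\bf Remark}. (1) Some hypothesis on the Lie algebra is needed for the upper bound, as $\alpha(\Z_{p}^{n})=n-1$. \\
(2) The proof of the lower bound does not use semisimplicity. Every $n\geq 14$ is the dimension of a product of copies of $\mathrm{SL}_{2}(\Z_{p})$ and $\mathrm{SL}_{3}(\Z_{p})$. So the infimum of $\alpha(G)$ over all compact $p$-adic analytic groups of dimension $n$ is $(3-2\sqrt{2})n+O(\sqrt{n\log n})$. The constant $3-2\sqrt{2}$ in the general lower bound is therefore the best possible.

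\end{document}
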